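\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gn}{{\mathfrak n}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\Sp}{\widehat{S^{+}}}
\def\phi{{\varphi}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{criterion}[theorem]{Criterion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
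\newtheorem{example}[theorem]{Example}

\title[Unmixed Ideals of Codimension 2]{Unmixed Ideals of Codimension 2 are\\ Complete Intersections or Golod}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Eisenbud's conjecture that an unmixed ideal of codimension 2 in a regular local ring, or a homogeneous one in a positively graded polynomial ring, defines either a complete intersection or a Golod ring. There is no restriction on the projective dimension or on the characteristic. In every codimension $c\geq 2$ we show that, for an unmixed ideal that is not a complete intersection, all $c$-fold products of elements of positive degree in the Tor algebra vanish. Both results have versions for ideals of finite projective dimension in any Noetherian local ring.
\end{abstract}

\maketitle

\section*{Introduction}

Our main result is the Codimension 2 Dichotomy conjectured by Eisenbud in \cite{Eis}:

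\begin{theorem}\label{main}
Let $I$ be an unmixed ideal of codimension $2$ in a regular local ring $S$, or an unmixed homogeneous ideal of codimension $2$ in a positively graded polynomial ring $S$ over a field. Then either $I$ is a complete intersection or $S/I$ is Golod.
\end{theorem}

The saturated ideal of an equidimensional projective scheme without embedded points is unmixed, so we obtain:

\begin{corollary}\label{schemes}
Let $X\subset\PP^n$ be a closed subscheme of pure codimension $2$, without embedded points. Unless $X$ is a complete intersection, its homogeneous coordinate ring is Golod.\qed
\end{corollary}

Eisenbud \cite{Eis} proved Theorem~\ref{main} when $\pd_S(S/I)\leq 3$, and hence Corollary~\ref{schemes} for curves in $\PP^3$. The theorem was also known for perfect ideals \cite[5.3.4]{Avr98}, for lattice ideals \cite{PS}, and for monomial ideals \cite{BCD}. In projective dimension $\leq 3$ the Golod property amounts to the vanishing of two multiplication maps in $\Tor^S(S/I,k)$. In general one must control all the products and all the higher Massey products, and our method is different from that of \cite{Eis}.

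The method applies in every codimension, and it does not need $S$ to be regular. We will deduce Theorem~\ref{main} from:

\begin{theorem}\label{general}
Let $(S,\gm,k)$ be a Noetherian local ring, let $c\geq 2$, and let $I\subsetneq S$ be an ideal of finite projective dimension such that $\depth S_P=c$ for every associated prime $P$ of $R=S/I$. Suppose that $I$ is not generated by a regular sequence.
\begin{enumerate}
\item The product of any $c$ elements of $\Tor^S_{>0}(R,k)$ is zero.
\item If $c=2$, then $R$ has an $S$-free DG algebra resolution $\FF$ such that $\FF\otimes_S\kappa$ admits a trivial Massey operation for some field extension $\kappa$ of $k$.
\end{enumerate}
\end{theorem}

When $S$ is regular the condition on associated primes says that $I$ is unmixed of codimension $c$. The Tor algebra of a complete intersection of codimension $c$ is an exterior algebra on $c$ generators, so part (1) characterizes complete intersections among unmixed ideals. It may be compared with Bruns' theorem that, over a regular local ring containing a field, any product of more than $\codim I$ elements of $\Tor_1^S(R,k)$ is zero \cite{Bru}. Part (2) is, up to the field extension, the condition that defines Golod homomorphisms in \cite{Avr86}.

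\smallskip
\noindent\textbf{Outline of the proof of Theorem~\ref{main}:}
In Section~\ref{sec:reduction} we reduce to the case where $S$ is a complete local domain of residue characteristic $p>0$. Products of classes in $\Tor_1$ are treated in Section~\ref{sec:tor1}, using a big Cohen-Macaulay algebra supported on a component of a link of $I$.

The central step is in Section~\ref{sec:nilpotent}. Let $S^+$ be the absolute integral closure of $S$, and let $J$ be the integral closure of $IS^+$. Because $I$ is unmixed, it is enough to apply the Brian\c con-Skoda theorem at its generic points, and this shows that $J^2$ lies in the ideal generated by $I$ after $p$-adic completion. Because perfect rings are Tor-independent, $J$ has no higher Tor with the residue field. Thus the classes in $\Tor^S_{\geq 2}(R,k)$ can be represented by cycles with coefficients in $J$, and any two such cycles multiply to zero. After passing to an ultrapower of $S^+$, the same is true for the classes in a hyperplane of $\Tor_1^S(R,k)$. Only one basis element is then left over, and in Section~\ref{sec:massey} we write down a trivial Massey operation explicitly.\qed

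\smallskip
\textbf{Convention:} The ring $S$ is Noetherian, but the $S$-algebras we construct often are not. DG algebras are associative, non-negatively graded and strictly graded-commutative, with differential $\partial$. For an ideal $\ga$ of a local ring $S$ we set $\codim\ga=\dim S-\dim S/\ga$, and the unit ideal has codimension $\infty$. In a regular local ring or a complete local domain this is the height.

\section{The Golod property and Massey operations}\label{sec:golod}

\subsection{A criterion for the Golod property}
Let $(S,\gm,k)$ be a regular local ring of dimension $d$, and let $R=S/I$ with $I\subset\gm^2$. Write $P^R_M(t)=\sum_i\dim_k\Tor_i^R(M,k)\,t^i$. The ring $R$ is \emph{Golod} if
\[
P^R_k(t)=\frac{(1+t)^d}{1+t-tP^S_R(t)}.
\]
We will verify this equality through Massey operations. For a homogeneous element $a$ of a DG algebra, set $\overline a=(-1)^{\deg a+1}a$.

\begin{definition}
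Let $D$ be a DG algebra and let $\mathcal B$ be a set of homogeneous elements of $H_{>0}(D)$. A \emph{trivial Massey operation on $\mathcal B$} assigns to each sequence $h_1,\dots,h_m$ in $\mathcal B$ an element $\gamma(h_1,\dots,h_m)\in D$ of degree $m-1+\sum\deg h_i$, in such a way that $\gamma(h)$ is a cycle representing $h$ and, for $m\geq 2$,
\begin{equation}\label{massey}
\partial\gamma(h_1,\dots,h_m)=\sum_{j=1}^{m-1}\overline{\gamma(h_1,\dots,h_j)}\,\gamma(h_{j+1},\dots,h_m).
\end{equation}
If $H_0(D)$ is a field, we say that $D$ \emph{admits a trivial Massey operation} if there is one on a homogeneous basis of $H_{>0}(D)$.
\end{definition}

\begin{criterion}[Golod; see {\cite[Theorem 5.2.2]{Avr98}}]\label{criterion}
If the Koszul complex on a minimal set of generators of the maximal ideal of $R$ admits a trivial Massey operation, then $R$ is Golod.\qed
\end{criterion}

The following standard remark lets us move between quasi-isomorphic DG algebras.

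\begin{lemma}\label{lift}
Let $\pi\colon C\to D$ be a surjective quasi-isomorphism of DG algebras.
\begin{enumerate}
\item If $x\in C$ is a cycle and $\pi(x)=\partial y$, then $y$ has a preimage $\tilde y$ with $\partial\tilde y=x$. In particular, cycles lift to cycles.
\item A set of homology classes has a trivial Massey operation in $C$ if and only if it has one in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y'$ is any preimage of $y$, then $\partial y'-x$ is a cycle of the exact complex $\ker\pi$, so $y'$ can be corrected by an element of $\ker\pi$. For (2), an operation in $C$ can be composed with $\pi$. An operation in $D$ can be lifted by (1) and induction on $m$, because the right side of \eqref{massey} is a cycle as soon as \eqref{massey} holds for shorter sequences.
\end{proof}

\subsection{The limits of the dichotomy}
Unmixedness cannot be dropped from our results, and the number $c$ of factors in Theorem~\ref{general}(1) cannot be lowered.

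\begin{example}
The Tor algebra of a sum of ideals in disjoint sets of variables is the tensor product of their Tor algebras. Hence the mixed codimension 2 ideal $(x^2,xy)+(z^2)\subset k[[x,y,z]]$ has a nonzero product in $\Tor_2$, and is neither Golod nor a complete intersection. Likewise
\[
(x,y)^2+(z_3^2,\dots,z_c^2)\subset k[[x,y,z_3,\dots,z_c]]
\]
is unmixed of codimension $c$, is not a complete intersection, and has a nonzero product of $c-1$ classes in $\Tor_1$. For $c\geq3$ it is not Golod.
\end{example}

\subsection{Origin of the ideas}
The plan of representing Koszul homology by cycles with coefficients in an ideal whose square lies in $I$ is used by Herzog and Huneke \cite{HeHu}, Rossi and \c Sega \cite[Lemma 1.2]{RS}, and Ahangari Maleki \cite[Lemma 2.1]{AM}. The last of these combines it with the Brian\c con-Skoda theorem to treat integral closures of high powers of an ideal. The use of big Cohen-Macaulay modules in Section~\ref{sec:tor1} is modeled on the order ideal arguments of Evans and Griffith \cite{EG} and Bruns \cite{Bru}. Inverting a sequence of roots of an element in a product of rings, as in Section~\ref{sec:nilpotent}, is a device of Gabber \cite{Gab}. The sequences in Lemma~\ref{chains} correspond to the higher homotopies of Shamash \cite{Sha}.

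\section{Reduction to the main case of Theorem~\ref{main}}\label{sec:reduction}

\noindent\textbf{Theorem~\ref{general} implies Theorem~\ref{main}:}
The graded case follows from the local case by localizing at the homogeneous maximal ideal, which preserves unmixedness and Betti numbers. So let $S$ be regular local, and suppose that $I$ is not a complete intersection. Then $I\subset\gm^2$: if $x\in I\setminus\gm^2$, then $I/(x)$ would be unmixed of codimension 1 in the factorial ring $S/(x)$, and hence principal.

Take $\FF$ and $\kappa$ as in Theorem~\ref{general}(2). By \cite[$0_{\rm III}$, 10.3.1]{EGA} there is a flat local map from $S$ to a Noetherian local ring $S'$ with maximal ideal $\gm S'$ and residue field $\kappa$; this ring is regular. If $K'$ is the Koszul complex over $S'$ on a regular system of parameters, then
\[
\FF\otimes_S\kappa\longleftarrow\FF\otimes_SK'\longrightarrow R\otimes_SK'
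\]
are surjective quasi-isomorphisms. By Lemma~\ref{lift} and Criterion~\ref{criterion}, the ring $R\otimes_SS'$ is Golod. The extension $S\to S'$ changes neither side of the equality defining the Golod property, so $R$ is Golod.\qed

\smallskip
To prove Theorem~\ref{general} we will change the ring $S$ in ways that may destroy the exactness of a resolution. We therefore keep only the numerical conditions that we need. Consider a DG algebra
\[
\FF:\quad 0\to F_\ell\xrightarrow{\phi_\ell}\cdots\to F_2\xrightarrow{\phi_2}F_1\xrightarrow{\phi_1}F_0=S
\]
of finitely generated free modules over a local ring $(S,\gm,k)$. Set $r_i=\sum_{j\geq i}(-1)^{j-i}\rank F_j$, and suppose that $r_1=1$ and $r_i\geq0$ for all $i$. Let $I(\phi_i)$ be the ideal of $r_i\times r_i$ minors of $\phi_i$ (the unit ideal if $r_i=0$), and set $I=I(\phi_1)=\phi_1(F_1)$.

\begin{definition}\label{admissible}
For $c\geq2$, we call $\FF$ \emph{$c$-admissible} if
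\begin{enumerate}
\item[(a)] the entries of $\phi_1$ and $\phi_2$ lie in $\gm$, and $\rank F_1>c$;
\item[(b)] $\codim I(\phi_i)\geq c$ for $1\leq i\leq c$, and $\codim I(\phi_i)\geq i+1$ for $i>c$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{technical}
Let $\FF$ be $c$-admissible and set $A=\FF\otimes_Sk$.
\begin{enumerate}
\item $H_{>0}(A)^c=0$.
\item If $c=2$, then $A\otimes_k\kappa$ admits a trivial Massey operation for some field extension $\kappa$ of $k$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Theorem~\ref{technical} implies Theorem~\ref{general}:}
Tate's construction \cite[Section 6.1]{Avr98}, started from a minimal set of generators of $I$, gives a DG algebra resolution $X$ of $R$ by finitely generated free modules, with $X_0=S$. For $\ell>\pd_SR$, the quotient $\FF=X/(X_{>\ell}+\partial X_{\ell+1})$ is a finite free DG algebra resolution.

Any prime $P\supset I$ contains an associated prime $Q$ of $R$, so the Auslander-Buchsbaum formula gives
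\[
\codim P\geq\depth S_P\geq\pd_{S_P}R_P\geq\pd_{S_Q}R_Q=\depth S_Q=c.
\]
Thus $I$ has grade $c$, and $r_i=\rank\phi_i$. As $I$ is not generated by a regular sequence, (a) holds. If $P\supset I(\phi_i)$, then $(\coker\phi_i)_P$ is not free, so $P\supset I$ and $\pd_{S_P}R_P\geq i$. This proves (b) for $i\leq c$. If $i>c$ then $\depth S_P>c$, so $P$ is not associated to $R$, and $\depth S_P=\pd_{S_P}R_P+\depth R_P\geq i+1$. Hence $\FF$ is $c$-admissible, and $H(A)=\Tor^S(R,k)$.\qed

\begin{lemma}\label{reduction}
It suffices to prove Theorem~\ref{technical} when $S$ is a complete local domain whose residue field is infinite and of characteristic $p>0$.
\end{lemma}

\begin{proof}
The truth of each conclusion is unaffected by an extension of the field $k$. Let $S\to S'$ be a local map of Noetherian local rings of the same dimension, with $\gm S'$ primary to the maximal ideal. Then $\dim S'/\ga S'\leq\dim S/\ga$ for every ideal $\ga$, so $\FF\otimes_SS'$ is $c$-admissible and we may replace $S$ by $S'$. In this way we can pass to $S[t]_{\gm S[t]}$, complete, and factor out a minimal prime of maximal dimension. It remains to deal with the case where $k$ has characteristic 0, so that $S\supset\QQ$.

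We use Hochster's finiteness theorem \cite[Theorem 8.4.1]{BH}: if a finite system of polynomial equations over $\ZZ$, in unknowns $x_1,\dots,x_d$ and others, has a solution in a Noetherian local ring containing a field in which $x_1,\dots,x_d$ is a system of parameters, then it has such a solution in a Noetherian local ring of prime characteristic.

Suppose that one of the two conclusions fails for $\FF$. Choose bases of the $F_i$, and let $\alpha$ be the list of the entries of the $\phi_i$ and the structure constants of the multiplication. In the affine space over $\ZZ$ with these coordinates, let $Z$ be the set of points that define, over their residue fields, a DG algebra for which this conclusion fails.

The set $Z$ is constructible, by Chevalley's theorem. Indeed, (1) fails exactly when, over some extension field, there are $c$ cycles of positive degree whose product is not a boundary. Conclusion (2) holds exactly when, over some extension field, there are cycles representing a basis of $H_{>0}$ together with a solution of \eqref{massey}. Each of these is a finite collection of polynomial equations and rank conditions in finitely many unknowns, since both sides of \eqref{massey} have degree $\geq 2m-2$ and $A_{>\ell}=0$.

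Hence there are integer polynomials $G_0,\dots,G_r$ such that $\{G_0\neq0,\ G_1=\dots=G_r=0\}$ is contained in $Z$ and contains the point defined by $\alpha$ modulo $\gm$. Let $x=x_1,\dots,x_d$ be a system of parameters of $S$, and let $c_i$ be the lower bound for $\codim I(\phi_i)$ in (b). For a large integer $\nu$ the following statements hold:
\begin{itemize}
\item $\alpha$ satisfies the axioms of a DG algebra;
\item $G_0(\alpha)$ is a unit, and the $\nu$-th powers of $G_1(\alpha),\dots,G_r(\alpha)$ and of the entries of $\phi_1,\phi_2$ lie in $(x)$;
\item for certain indices $i\leq\ell$ we have $1\in I(\phi_i)$, and for each of the others there are $d-c_i$ elements of $(x)$ that, together with $I(\phi_i)$, generate an ideal containing $x_1^\nu,\dots,x_d^\nu$.
\end{itemize}
They can be written as polynomial equations over $\ZZ$ in $x$, $\alpha$ and finitely many auxiliary unknowns. The solution supplied by Hochster's theorem is a $c$-admissible DG algebra, over a local ring of prime characteristic, whose closed fiber lies in $Z$. Thus a counterexample in characteristic 0 gives one in characteristic $p$.
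\end{proof}

For the rest of the paper $S$ is as in Lemma~\ref{reduction}, $\FF$ is $c$-admissible, and $A=\FF\otimes_Sk$. By (a), we have $H_1(A)=A_1$. If a prime $P$ does not contain $I$, then $1$ is a boundary in the DG algebra $\FF_P$, so $\FF_P$ is split exact. It follows that $I\subset\sqrt{I(\phi_i)}$ and, taking $P=0$, that $\rank\phi_i=r_i$.

\section{Tools}\label{sec:tools}

We collect four known theorems, and the two consequences of them that we will use. For a domain $T$, let $T^+$ be the integral closure of $T$ in an algebraic closure of its fraction field, and let $\widehat{T^+}$ be the $p$-adic completion of $T^+$. If $T$ has characteristic $p$, then $\widehat{T^+}=T^+$. A module $M$ over a Noetherian local ring $(T,\gm_T)$ is \emph{balanced big Cohen-Macaulay} if $\gm_TM\neq M$ and every system of parameters is a regular sequence on $M$.

\begin{theorem}[Hochster-Huneke \cite{HH92}, Bhatt \cite{Bha}; see {\cite[Theorem 2.5]{BMP}}]\label{bigCM}
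If $T$ is a complete Noetherian local domain of residue characteristic $p>0$, then $\widehat{T^+}$ is a balanced big Cohen-Macaulay $T$-algebra.\qed
\end{theorem}

The next result is a form of the Brian\c con-Skoda theorem. It is due to Hochster and Huneke \cite[Theorem 7.1]{HH95} in characteristic $p$. In mixed characteristic it is \cite[Corollary 5.1]{RVS}, which refines results of Heitmann.

\begin{theorem}\label{skoda}
With $T$ as in Theorem~\ref{bigCM}, let $\ga\subset T$ be an ideal generated by $c$ elements. Every element of $T$ that is integral over $\ga^c$ lies in $\ga\widehat{T^+}$.\qed
\end{theorem}

We need the Buchsbaum-Eisenbud acyclicity criterion with coefficients in an arbitrary module. Applied to the complex $F_\ell\to\dots\to F_m$, it gives:

\begin{theorem}[{\cite[Theorem 9.1.6]{BH}}]\label{acyclic}
Let $M$ be an $S$-module and let $m\geq0$. Suppose that for each $i>m$ the ideal $I(\phi_i)$ is the unit ideal or contains an $M$-regular sequence of length $i-m$. Then $H_i(\FF\otimes_SM)=0$ for $i>m$.\qed
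\end{theorem}

\begin{lemma}\label{depth}\leavevmode
\begin{enumerate}
\item $H_i(\FF\otimes_S\Sp)=0$ for $i>0$. If $0\neq s\in S$ and $\codim(I,s)>c$, then $s$ is a nonzerodivisor on $\Sp/I\Sp$.
\item Let $P$ be a prime of codimension $c$ and let $E=\widehat{(S/P)^+}$. Then $H_i(\FF\otimes_SE)=0$ for $i>c$, and every $s\in S\setminus P$ is a nonzerodivisor on $H_c(\FF\otimes_SE)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $s\in\gm$. If $M$ is balanced big Cohen-Macaulay over $S/\gb$, then the hypothesis of Theorem~\ref{acyclic} holds whenever
\[
\codim(I(\phi_i)+\gb)-\codim\gb\geq i-m\qquad\text{for all } i>m.
\]
For (1) take $m=0$, and $\gb=0$ or $\gb=(s)$. The inequality follows from Definition~\ref{admissible}(b), except when $\gb=(s)$ and $i=c$, where it follows from $I\subset\sqrt{I(\phi_c)}$. For (2) take $m=c$, and $\gb=P$ or $\gb=(P,s)$; the inequality again follows from (b).

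Writing $E=\Sp$ in case (1), we conclude in both cases that $\FF\otimes E$ and $\FF\otimes E/sE$ have no homology in degrees $>m$. The exact sequence $0\to E\xrightarrow{s}E\to E/sE\to0$ now shows that $s$ is a nonzerodivisor on $H_m(\FF\otimes E)$.
\end{proof}

The last theorem concerns \emph{perfect} rings, that is, rings of characteristic $p$ whose Frobenius map is bijective.

\begin{theorem}[{Bhatt-Scholze \cite[Lemma 3.16]{BS}}]\label{perfect}
If $T_1\leftarrow T\to T_2$ are maps of perfect rings, then $\Tor_i^T(T_1,T_2)=0$ for $i>0$.\qed
\end{theorem}

We apply it to a Rees algebra with fractional degrees.

\begin{lemma}\label{torvanishing}
Let $B$ be a local domain, not necessarily Noetherian, with algebraically closed fraction field $\Omega$ and residue field $\kappa$ of characteristic $p$. Let $J_t$, for $0\leq t\in\ZZ[1/p]$, be ideals of $B$ such that
\begin{equation}\label{filtration}
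J_0=B,\qquad J_sJ_t\subset J_{s+t},\qquad J_t=\{x\in\Omega\mid x^p\in J_{pt}\}.
\end{equation}
Then $\Tor_i^B(J_t,\kappa)=0$ for all $t$ and all $i>0$.
\end{lemma}

\begin{proof}
Choose $\pi_0=p,\pi_1,\pi_2,\dots$ in $\Omega$ with $\pi_{n+1}^p=\pi_n$. They lie in $B$ by \eqref{filtration}. Let $\gb=\bigcup_n\pi_nB$, which is zero if $B$ has characteristic $p$.

We claim that the ring $\mathcal R=\bigoplus_tJ_t/\gb J_t$ is perfect. It has characteristic $p$, so it suffices to show that the Frobenius map $J_t/\gb J_t\to J_{pt}/\gb J_{pt}$ is bijective. It is surjective by \eqref{filtration}, and it is clearly injective if $\gb=0$. If $\gb\neq0$ and $x^p\in\pi_nJ_{pt}$, then $(x/\pi_{n+1})^p\in J_{pt}$, so $x\in\pi_{n+1}J_t$. This proves the claim. In particular $B/\gb=\mathcal R_0$ and its quotient field $\kappa$ are perfect.

Since $J_t$ is torsion-free, $\Tor_i^B(J_t,B/\gb)=\varinjlim\Tor_i^B(J_t,B/\pi_nB)=0$ for $i>0$. Therefore $\Tor_i^B(J_t,\kappa)=\Tor_i^{B/\gb}(J_t/\gb J_t,\kappa)$. This is a direct summand of $\Tor_i^{B/\gb}(\mathcal R,\kappa)$, which vanishes for $i>0$ by Theorem~\ref{perfect}.
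\end{proof}

\section{\texorpdfstring{$\Tor_1\otimes\cdots\otimes\Tor_1\to\Tor_c$}{Products of classes in Tor1}}\label{sec:tor1}

\begin{proposition}\label{link}
Given $\zeta_1,\dots,\zeta_c\in A_1$, there are lifts $e_1,\dots,e_c\in F_1$, an $S$-algebra $E$, and an $S$-linear map $\rho\colon E\to k$ with $\rho(1)=1$, such that
\begin{enumerate}
\item the $e_i$ are cycles in $\FF\otimes_SE$, and their product is a boundary there;
\item $H_i(\FF\otimes_SE)=0$ for $i>c$.
\end{enumerate}
In particular $\zeta_1\cdots\zeta_c=0$ in $H_c(A)$.
\end{proposition}

\begin{proof}
By changing the lift $e_i$ we can change $f_i=\partial e_i$ by any element of $\gm I$. No prime of codimension $<c$ contains $\gm I$, so by the coset form of prime avoidance we can choose the lifts successively so that $f=f_1,\dots,f_c$ is part of a system of parameters.

We first show that $IS_P\neq(f)S_P$ for some minimal prime $P$ of $(f)$. Otherwise $sI\subset(f)$ for some $s$ outside all these primes. By Theorem~\ref{bigCM}, $s$ is a nonzerodivisor on $\Sp/(f)\Sp$, so $I\Sp=(f)\Sp$. By Lemma~\ref{depth}(1), $\FF\otimes\Sp$ and the Koszul complex on $f$ are then $\Sp$-free resolutions of the same module. Tensor both with the residue field of a maximal ideal containing $\gm\Sp$. Comparing $H_1$ gives $\rank F_1=c$, contrary to Definition~\ref{admissible}(a).

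Fix such a prime $P$. It has codimension $c$, so it does not contain $I(\phi_{c+1})$, and thus $M=(\coker\phi_{c+1})_P$ is free. We claim that $\epsilon=e_1\cdots e_c$ maps to zero in $M/PM$. If not, there is a linear form $\lambda\colon(F_c)_P\to S_P$ with $\lambda\phi_{c+1}=0$ and $\lambda(\epsilon)=1$. For every $e\in F_1$ we then have
\[
0=\lambda(\partial(e\epsilon))=\partial e-\lambda(e\,\partial\epsilon).
\]
Since $\partial\epsilon\in(f)F_{c-1}$, this gives $IS_P=(f)S_P$, a contradiction.

Consequently $s\epsilon\in\partial F_{c+1}+PF_c$ for some $s\notin P$. Let $E=\widehat{(S/P)^+}$. In $\FF\otimes E$ the $e_i$ are cycles and $s\epsilon$ is a boundary. Lemma~\ref{depth}(2) shows that $\epsilon$ is a boundary, and also gives (2). Since $1$ is nonzero in the $k$-vector space $E/\gm E$, the map $\rho$ exists. Applying $\FF\otimes\rho$ proves the last assertion.
\end{proof}

\section{\texorpdfstring{$\Tor_{\geq2}$}{Higher Tor} comes from a nilpotent ideal}\label{sec:nilpotent}

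\begin{theorem}\label{nilpotent}
Let $\gq\subset S$ be a prime that does not contain $I$. There are a field extension $\kappa$ of $k$, surjective quasi-isomorphisms of DG algebras
\[
A\otimes_k\kappa\longleftarrow C\longrightarrow D,
\]
and a DG ideal $N\subset D$ with the following properties, where we identify $H(D)$ with $H(A)\otimes_k\kappa$.
\begin{enumerate}
\item $N^c=0$.
\item $H_i(D/N)=0$ for $i\geq2$. Hence every class in $H_{\geq2}(D)$ is represented by a cycle in $N$.
\item If $e\in F_1$ and $\partial e\in\gq$, then the class of $e$ in $H_1(A)$ is represented by a cycle in $N$.
\end{enumerate}
\end{theorem}

Let $J\subset S^+$ be the integral closure of $IS^+$, and let $I^*\subset S^+$ be the preimage of $I\Sp$. Let $L$ be the kernel of the map of DG algebras $\FF\otimes_SS^+\to S^+/I^*$.

\begin{lemma}\label{sandwich}
We have $J^c\subset I^*\subset J$, and multiplication by $p$ is bijective on $H(L)$.
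\end{lemma}

\begin{proof}
The ideal $I$ has codimension exactly $c$, since otherwise Lemma~\ref{depth}(1) would make an element of $I$ a nonzerodivisor on the nonzero ring $\Sp/I\Sp$. Let $P_1,\dots,P_m$ be the primes of codimension $c$ containing $I$. Each $S_{P_j}$ has dimension $c$ and infinite residue field, so $IS_{P_j}$ has a reduction generated by $c$ elements \cite[Proposition 8.3.7]{HS}. Whether given elements generate a reduction depends only on their classes modulo $P_jIS_{P_j}$. Applying the Chinese remainder theorem in the semilocalization of $S$ at $P_1,\dots,P_m$ and clearing denominators, we find an ideal $\ga\subset I$, generated by $c$ elements, that is a reduction of $I$ at every $P_j$. By prime avoidance there is an $s\notin\bigcup P_j$ such that $sI$ is integral over $\ga$.

Let $u\in J^c$. Then $s^cu$ is integral over $\ga^cT$ for some finite extension $T\subset S^+$ of $S$ containing $u$. The ring $T$ is a complete local domain with $T^+=S^+$, so Theorem~\ref{skoda} gives $s^cu\in\ga\Sp\subset I\Sp$. Since $\codim(I,s)>c$, Lemma~\ref{depth}(1) gives $u\in I^*$.

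Next let $u\in I^*$, and set $T=S[u]$. For every $j$ we have $u\in(I,p^j)S^+$, so $u$ is integral over $(I,p^j)T$. In a Noetherian local ring, an element that is integral over $\gb+\gm_T^j$ for all $j$ is integral over the ideal $\gb$ \cite[Section 6.8]{HS}. Thus $u\in J$.

Finally, $H_0(L)=I^*/IS^+$ and $H_i(L)=H_i(\FF\otimes S^+)$ for $i>0$. Let $Q$ be the mapping cone of $S^+\to\Sp$. Since $\FF\otimes\Sp$ has no homology in positive degrees, the long exact sequence gives $H_i(L)\cong H_{i+1}(\FF\otimes Q)$ for all $i\geq0$. In characteristic $p$ the complex $Q$ is exact, so $H(L)=0$. In mixed characteristic, $S^+$ and $\Sp$ have no $p$-torsion and agree modulo $p$. Hence multiplication by $p$ is a quasi-isomorphism of $Q$, and so of $\FF\otimes Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nilpotent}]
We first enlarge $S^+$ in a way that depends on $\gq$. Since $\gq\neq\gm$, the local domain $S/\gq$ is dominated by a discrete valuation ring of its fraction field. Extend the valuation to the algebraic closure, and compose with a map $S^+\to(S/\gq)^+$ extending $S\to S/\gq$. We get a function $v\colon S^+\to[0,\infty]$ satisfying the rules for a valuation. It is positive on $\gm$, and an element of $S$ has value $\infty$ if and only if it lies in $\gq$.

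Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. The ultrapower $M_{\mathcal U}$ of an $S^+$-module $M$ consists of the sequences $(x_n)$ in $M$, modulo those that vanish on a set in $\mathcal U$. The ring $S^+_{\mathcal U}$ is a domain with algebraically closed fraction field, and
\[
\gn=\{(x_n)\in S^+_{\mathcal U}\mid \textstyle\lim_{\mathcal U}v(x_n)>0\}
\]
is a prime ideal containing $\gm$. Write $M'$ for the localization of $M_{\mathcal U}$ at $\gn$. Set $B=(S^+)'$, and let $\kappa$ be its residue field. Then $M\mapsto M'$ is an exact $S^+$-linear functor to $B$-modules.

For $0\leq t\in\ZZ[1/p]$, let $J_t$ be the set of $x$ in the fraction field of $S^+$ such that $w(x)\geq t\,w(I)$ for all valuations $w$ of this field that are non-negative on $S^+$. (The value groups are divisible.) By the valuative criterion for integral dependence, $J_0=S^+$ and $J_1=J$. These ideals of $S^+$ satisfy the identities \eqref{filtration}. The identities pass to ultrapowers, term by term. They also pass to localizations, since $bx^p\in J_{pt}$ implies $(bx)^p\in J_{pt}$ for any $b$ in the ring. So Lemma~\ref{torvanishing} applies to the ideals $J_t'\subset B$, and gives
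\begin{equation}\label{vanish}
\Tor_i^B(B/J',\kappa)=0\qquad\text{for } i\geq2.
\end{equation}

Let $K\to\kappa$ be a $B$-free DG algebra resolution with $K_0=B$, obtained by Tate's construction with infinitely many variables. Define
\[
C=\FF\otimes_SK,\qquad D=\bigl(B/(I^*)'\bigr)\otimes_BK,\qquad N=J'D.
\]
Since $\FF$ is a finite free complex, the surjection $C\to\FF\otimes_S\kappa=A\otimes_k\kappa$ is a quasi-isomorphism. The surjection $C=(\FF\otimes_SB)\otimes_BK\to D$ has kernel $L'\otimes_BK$. By Lemma~\ref{sandwich}, multiplication by $p$ is a quasi-isomorphism of $L'$, and hence of $L'\otimes_BK$. It is also null-homotopic on $L'\otimes_BK$, because $p$ is a boundary in $K$. Thus the kernel is exact, and $C\to D$ is a quasi-isomorphism.

Lemma~\ref{sandwich} gives $(J')^c\subset(I^*)'\subset J'$. The first inclusion proves (1). The second shows that $D/N=(B/J')\otimes_BK$, so (2) follows from \eqref{vanish}.

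For (3), set $g=\partial e\in I\cap\gq$ and choose $f\in I\setminus\gq$. Take $f_n,g_n\in S^+$ with $f_n^n=f$ and $g_n^n=g$, and consider the elements
\[
u=(f_n),\qquad y=(g_n),\qquad a=(f_ng_n^{n-1})
\]
of $B$. They satisfy $ug=ya$. Since $v(f_n)=v(f)/n$ tends to $0$, the element $u$ is a unit. Since $v(g_n)=\infty$, the element $y$ lies in the maximal ideal, so $y=\partial\omega$ for some $\omega\in K_1$. Since $(f_ng_n^{n-1})^n=fg^{n-1}\in I^n$, we have $a\in J'$. Now
\[
e\otimes1-1\otimes u^{-1}a\,\omega
\]
is a cycle of $C$. Its image in $A\otimes_k\kappa$ is the class of $e$, and its image in $D$ lies in $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{technical}(1)]
Let $h_1,\dots,h_c\in H_{>0}(A)$ be homogeneous, numbered so that those of degree 1 are $h_1,\dots,h_r$. If $r=c$, their product is zero by Proposition~\ref{link}. If $r<c$, lift $h_1,\dots,h_r$ to $e_1,\dots,e_r\in F_1$ and let $\gq$ be a minimal prime of $(\partial e_1,\dots,\partial e_r)$. By Krull's theorem $\codim\gq\leq r<c$, so $\gq$ does not contain $I$. By Theorem~\ref{nilpotent}, all of $h_1,\dots,h_c$ are represented by cycles in an ideal $N$ with $N^c=0$. Their product therefore vanishes in $H(A)\otimes_k\kappa$, and so in $H(A)$.
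\end{proof}

\section{The higher Massey products}\label{sec:massey}

In this section $c=2$. We first strengthen the vanishing of products with a class of degree 1.

\begin{lemma}\label{chains}
Let $\zeta\in A_1$ and let $h\in H_j(A)$ with $j\geq1$. There are elements $x_i\in A_{j+2i}$, for $i\geq0$, such that $x_0$ is a cycle representing $h$ and $\partial x_{i+1}=\zeta x_i$ for all $i$.
\end{lemma}

\begin{proof}
In any DG algebra, if $z$ is a cycle of degree 1 and $\partial x$ is a multiple of $z$, then $zx$ is a cycle, because $z^2=0$.

Suppose $j=1$. Apply Proposition~\ref{link} to $\zeta$ and $h$, obtaining $e_1,e_2,E$ and $\rho$. In $\FF\otimes E$ set $\tilde x_0=e_2$, and choose $\tilde x_1$ with $\partial\tilde x_1=e_1e_2$. Inductively, for $i\geq1$ the cycle $e_1\tilde x_i$ has degree $>2$, so it is the boundary of some $\tilde x_{i+1}$. Take $x_i$ to be the image of $\tilde x_i$ under the $\FF$-linear chain map $\FF\otimes\rho$.

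Suppose $j\geq2$. Lift $\zeta$ to $e\in F_1$, and let $\gq$ be a minimal prime of $(\partial e)$. It has codimension $\leq1$, so Theorem~\ref{nilpotent} applies, and both $\zeta$ and $h$ are represented by cycles in $N$. Lift these to cycles $\tilde z,\tilde x_0\in C$. Since $N^2=0$, the cycle $\tilde z\tilde x_0$ lies in the kernel of $C\to D$, which is an exact DG ideal. So we can successively choose $\tilde x_1,\tilde x_2,\dots$ in this kernel with $\partial\tilde x_{i+1}=\tilde z\tilde x_i$. Because $H_1(A)=A_1$, the image of $\tilde z$ in $A\otimes_k\kappa$ is $\zeta\otimes1$. Map the $\tilde x_i$ to $A\otimes_k\kappa$, and then to $A$ by means of a $k$-linear retraction $\kappa\to k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{technical}(2)]
We begin by finding a prime $\gq$ for which Theorem~\ref{nilpotent}(3) covers a hyperplane of $A_1$. Extend a nonzero $f\in I$ to a system of parameters $f,t_2,\dots,t_d$, and let $\gq\supset(t_2,\dots,t_d)$ be a prime with $\dim S/\gq=1$. Then $f\notin\gq$. Choose a prime $\gq^+\subset S^+$ lying over $\gq$. Since $S$ is complete, the normalization $V$ of $S/\gq$ is a discrete valuation ring, and it is contained in $(S/\gq)^+=S^+/\gq^+$.

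Number a basis $e_1,\dots,e_m$ of $F_1$ so that $\partial e_1$ generates $IV$. For $i\geq2$ there is then a $b_i\in S^+$ with $\partial e_i-b_i\partial e_1\in\gq^+$. As in Lemma~\ref{reduction}, we may replace $S$ by the complete local domain $S[b_2,\dots,b_m]$. We replace $\gq$ by the contraction of $\gq^+$, and $e_i$ by $e_i-b_ie_1$ for $i\geq 2$. Now
\[
I\not\subset\gq\qquad\text{and}\qquad\partial e_2,\dots,\partial e_m\in\gq.
\]

Let $\kappa,C,D,N$ be given by Theorem~\ref{nilpotent} for this $\gq$. Let $\zeta\in A_1$ be the class of $e_1$. Let $\mathcal W$ consist of the classes of $e_2,\dots,e_m$ and a homogeneous basis of $H_{\geq2}(A)$. Then $\mathcal B=\{\zeta\}\cup\mathcal W$ is a basis of $H_{>0}(A)\otimes_k\kappa$, and every element of $\mathcal W$ maps to zero in $H(D/N)$.

Lift $\zeta\otimes1$ to a cycle of $C$, and let $z$ be its image in $D$. Fix $h\in\mathcal W$. Using Lemma~\ref{lift}(1), lift the sequence of Lemma~\ref{chains} to $C$, one term at a time, and map it to $D$. We obtain elements $x_i\in D$ such that $x_0$ represents $h$ and $\partial x_{i+1}=zx_i$.

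We next move this sequence into $N$. Setting $y_{-1}=0$, we choose $y_0,y_1,\dots\in D$ so that
\[
h^{(i)}:=x_i+zy_{i-1}-\partial y_i\ \in N.
\]
This is possible for $i=0$, because $x_0$ is a boundary modulo $N$. If $h^{(i)}\in N$, then
\[
\partial(x_{i+1}+zy_i)=zx_i-z\,\partial y_i=zh^{(i)}\in N.
\]
Thus $x_{i+1}+zy_i$ is a cycle modulo $N$ of degree at least 3, and $y_{i+1}$ exists by Theorem~\ref{nilpotent}(2). The cycle $h^{(0)}$ represents $h$, and the last display shows that $\partial h^{(i+1)}=zh^{(i)}$.

Now define $\gamma$, with values in $D$, by
\[
\gamma(\zeta)=z,\qquad
\gamma(\underbrace{\zeta,\dots,\zeta}_{a},h,\underbrace{\zeta,\dots,\zeta}_{b})=(-1)^b\binom{a+b}{a}\,h^{(a+b)}\quad\text{for } h\in\mathcal W,\ a,b\geq0,
\]
and let $\gamma$ be zero on all other sequences in $\mathcal B$. We check \eqref{massey} according to the number of entries from $\mathcal W$.

If there are none, both sides vanish, since $z^2=0$. If there are at least two, the left side is zero. In each product on the right, either one factor involves at least two entries from $\mathcal W$, and so is zero, or each factor involves exactly one, and the product lies in $N^2=0$.

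If there is exactly one entry $h$ from $\mathcal W$, with $a$ copies of $\zeta$ before it and $b$ after it, then the only terms that can be nonzero are those in which one factor is $\gamma(\zeta)$. We have $\overline z=z$, and $\overline x\,z=-zx$ for every homogeneous $x$. So the right side of \eqref{massey} is
\[
\left[(-1)^b\binom{a+b-1}{a-1}-(-1)^{b-1}\binom{a+b-1}{a}\right]zh^{(a+b-1)}
=(-1)^b\binom{a+b}{a}\,\partial h^{(a+b)},
\]
as required. Here the first binomial coefficient is zero if $a=0$, and the second is zero if $b=0$.

Thus $\gamma$ is a trivial Massey operation on $\mathcal B$ in $D$. By Lemma~\ref{lift}(2) there is one in $C$, and then one in $A\otimes_k\kappa$.
\end{proof}

\noindent\textbf{Conclusion of the proof of Theorem~\ref{main}:}
Both parts of Theorem~\ref{technical} are now proved over complete local domains with infinite residue field of characteristic $p$. By Lemma~\ref{reduction} they hold over every Noetherian local ring. Theorems~\ref{general} and~\ref{main} follow, as shown in Section~\ref{sec:reduction}.\qed

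\end{document}
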